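\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Short geodesics on manifolds of finite volume]{Short closed geodesics and geodesic nets on complete manifolds of finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete Riemannian sphere or plane of finite area $A$ has a closed geodesic of length at most $2\sqrt{2A}$. This halves the previous bounds of Rotman and of Beach and Rotman.

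We also show that no such inequality exists for complete manifolds of finite volume in any dimension $n\geq 3$, even if closed geodesics are replaced by stationary geodesic nets.
\end{abstract}

\maketitle

\section{Main results.}

The paper compares two lengths with the volume of a manifold.

\begin{definition}
A \emph{geodesic net} in a Riemannian manifold $M$ is a map of a finite connected multigraph, with at least one edge, into $M$ such that:
\begin{enumerate}
\item every edge is mapped to a non-constant geodesic;
\item at every vertex the outgoing unit tangent vectors of the edges add up to zero.
\end{enumerate}
Different edges may have the same image, and the length of the net is the sum of the lengths of all its edges. We write $l_{net}(M)$ for the infimum of the lengths of geodesic nets, and $l(M)$ for the infimum of the lengths of non-constant closed geodesics. Thus $l_{net}(M)\leq l(M)$.
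\end{definition}

M. Gromov \cite{G} asked whether $l(M)\leq c(n)\vol(M)^{1/n}$ for closed $n$-dimensional manifolds. A. Nabutovsky and R. Rotman \cite{NR2} proved this inequality for $l_{net}$. G. Chambers, Y. Liokumovich, Nabutovsky and Rotman \cite{CLNR} found geodesic nets on non-compact manifolds with locally convex ends, and I. Beach \cite{Be} estimated the length of a shortest one when the volume is finite. This leaves the following question.

\begin{question}\label{question}
For which $n\geq 2$ is there a constant $c(n)$ such that $l_{net}(M)\leq c(n)\vol(M)^{1/n}$ for \emph{every} complete $n$-dimensional manifold of finite volume?
\end{question}

For surfaces C. Croke \cite{C} proved such a bound even for $l(M)$, and the problem is to find the constant. The expected extremal sphere is glued from two flat equilateral triangles.

\begin{conjecture}[Calabi, Croke]\label{CC}
Every Riemannian $2$-sphere of area $A$ satisfies $l(M)\leq 12^{1/4}\sqrt A$.
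\end{conjecture}

We prove two theorems, one for surfaces and one for all higher dimensions.

\begin{theorem}\label{surfaces}
Let $M$ be a complete Riemannian surface of finite area $A$, diffeomorphic to $S^2$ or to $\R^2$. Then $M$ has a non-constant closed geodesic of length at most $2\sqrt{2A}$.
\end{theorem}

\begin{theorem}\label{example}
For every $n\geq 3$ and $v>0$ there is a complete metric of volume $v$ on $\R\times T^{n-1}$ in which every geodesic net, and hence every non-constant closed geodesic, has length at least $1$.
\end{theorem}

Theorem \ref{example} settles Question \ref{question}: the constant exists only for $n=2$. Theorem \ref{surfaces} falls short of Conjecture \ref{CC}. It lowers the known constant from $4\sqrt2\approx 5.66$ to $2\sqrt 2\approx 2.83$, while the conjectured value is $12^{1/4}\approx 1.86$.

The history of this constant is as follows. Croke's value was $31$. For spheres it was reduced by Nabutovsky and Rotman \cite{NR1} and by S. Sabourau \cite{S1}, and in 2006 Rotman \cite{R} obtained $4\sqrt2$. Beach and Rotman \cite{BR} obtained $4\sqrt 2$ for orientable surfaces with one end, and $2\sqrt2$ when there are at least two ends. To our knowledge these are the best earlier bounds for arbitrary spheres and planes. Conjecture \ref{CC} is known for metrics close to the conjectured extremal one \cite{S2}, and sharp bounds are known for spheres with three or four punctures \cite{JS}.

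The proof of Theorem \ref{surfaces} has a by-product. M. Berger showed that a $2$-sphere with an involution that moves every point by at least $D$ has area at least $D^2/2$. The expected optimal constant is $4/\pi$, the value for the round sphere (see the survey \cite{CK}).

\begin{theorem}\label{displacement}
Let $M$ be a Riemannian $2$-sphere, and $T:M\to M$ a continuous map with $d(x,T(x))\geq D>0$ for all $x$. Then the area of $M$ is at least $D^2$.
\end{theorem}

Our strategy for Theorem \ref{surfaces} is that of \cite{CLNR}, which goes back to \cite{G}. If there are no short closed geodesics, then short curves and short flowers (wedges of loops) have canonical fillings, and these fillings can be assembled into something that cannot exist. As in \cite{CLNR}, the fillings are \emph{weak}: a curve that has entered a locally convex end never returns, so we stop following it. We keep only one bit of information about a filling, its degree modulo $2$ at a chosen point. The improvement comes from the way the fillings are assembled, which uses only flowers with two petals and needs no case analysis.

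Two other ideas are borrowed. The fact that a balanced vertex of degree four on a surface yields a closed geodesic was used by E. Calabi and J. Cao \cite{CaCa} and in \cite{NR1,S1,R}. The device of choosing two short level sets of a distance function and cutting the band between them along shortest paths comes from the planar separator theorems of R. Lipton and R. Tarjan \cite{LT} and G. Miller \cite{Mi}. Also, the strong indices defined below are close to the antipodalities of P. Seymour and R. Thomas \cite{ST}.

\section{An index that cannot exist.}

In this section and the next, $M$ is a complete surface of finite area $A$ diffeomorphic to $S^2$ or $\R^2$. All chains and homology groups have coefficients in $\Z_2$. The length of a path $a$ is denoted by $|a|$.

Let $\Omega_L$ be the space of maps $\R/\Z\to M$ with Lipschitz constant less than $L$, with the uniform topology. Every closed curve of length less than $L$ has a parametrization in $\Omega_L$. Each of the following \emph{moves} is realized by a path in $\Omega_L$:
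\begin{itemize}
\item[(a)] changing the parametrization or the base point, keeping the direction;
\item[(b)] deleting a part of the form $c^{-1}c$;
\item[(c)] replacing an arc shorter than the injectivity radius at its initial point by the minimizing geodesic with the same endpoints.
\end{itemize}
For (a), interpolate linearly between the arclength functions. For (b), retract $c$ along itself. These homotopies stay in the image of the curve. For (c), replace longer and longer initial parts of the arc by minimizing geodesics.

\begin{definition}\label{index}
Let $P\in M$. An \emph{$L$-index} at $P$ is a function $\nu$ with values in $\Z_2$, defined on the curves in $\Omega_L$ that avoid $P$, such that:
\begin{enumerate}
\item $\nu$ is locally constant, does not change when a curve is reversed, and vanishes on constant curves;
\item $\nu=1$ on all sufficiently small metric circles centered at $P$, and $\nu=0$ on all curves outside some compact set;
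\item if $a,b,c$ are paths in $M\setminus\{P\}$ with the same initial point and the same final point, and $|a|+|b|+2|c|<L$, then
\begin{equation}\label{theta}
\nu(ab^{-1})=\nu(ac^{-1})+\nu(cb^{-1}).
\end{equation}
\end{enumerate}
The index is \emph{strong} if \eqref{theta} holds whenever each of the three closed curves in it is shorter than $L$.
\end{definition}

One should think of $\nu(\gamma)$ as the number of times a preferred filling of $\gamma$ covers $P$. By (1), it is unchanged by moves that stay away from $P$.

\begin{proposition}\label{impossible}
If $M$ has an $L$-index, then $A\geq L^2/8$. If it has a strong $L$-index, then $A\geq L^2/4$.
\end{proposition}

We prove both assertions together. Put $\kappa=4$ for the first and $\kappa=2$ for the second.

Let $f=d(P,\cdot)$. By a theorem of P. Hartman (\cite{H}; see also \cite[Section 4.4]{SST}), for almost every $t>0$ the set $\{f\leq t\}$ is a compact surface with boundary $f^{-1}(t)$, and this boundary is a finite, possibly empty, union of disjoint piecewise smooth simple closed curves. We call such $t$ \emph{regular}, and denote the length of $f^{-1}(t)$ by $\ell(t)$. The coarea formula gives
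\begin{equation}\label{coarea}
\int_0^\infty \ell(t)\,dt=A.
\end{equation}
If $t$ is regular and $\ell(t)<L$, let $N(t)\in\Z_2$ be the sum of the values of $\nu$ on the components of $f^{-1}(t)$.

The next lemma compares two levels. It makes no assumption on the lengths of the levels between them.

\begin{lemma}\label{band}
Let $s<t$ be regular, $h=t-s$ and $\lambda=\max\{\ell(s),\ell(t)\}$. If $\lambda+\kappa h<L$, then $N(s)=N(t)$.
\end{lemma}

\begin{proof}
Let $W$ be a component of the compact surface $\{s\leq f\leq t\}$. For $v\in W$ choose a minimizing geodesic from $v$ to $P$, and call its part in $\{f\geq s\}$ the \emph{rung} of $v$. The rung lies in $W$, has length at most $h$, and ends at a point $\pi(v)\in f^{-1}(s)$.

In particular, $W$ contains a component $I$ of $f^{-1}(s)$. It contains only one. Indeed, $I$ separates $M$, with the connected set $\{f<s\}$ on one side and $W\setminus I$ on the other, and every other component of $f^{-1}(s)$ lies in the closure of $\{f<s\}$. It is therefore enough to show that
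\begin{equation}\label{oneband}
\nu(I)=\sum_O\nu(O),
\end{equation}
where $O$ runs over the components of $f^{-1}(t)$ contained in $W$.

Choose $\delta>0$ such that $\lambda+\kappa h+2\delta<L$, and such that $10\delta$ is less than $s$ and less than the injectivity radius at all points of $W$. Triangulate $W$ so that the triangles have diameter less than $\delta$ and the boundary edges have length less than $\delta$. For adjacent vertices $u,v$ let $[u,v]$ be the minimizing geodesic between them. Fix a point $o\in I$ different from $\pi(v)$ for every vertex $v$.

All curves and moves below avoid $P$. We will apply \eqref{theta} only to triples $a,b,c$ for which each of the three closed curves has length at most $\lambda+2h+2\delta$, and
$$|a|+|b|+2|c|\leq\lambda+4h+2\delta .$$
Call such triples \emph{admissible}. By the choice of $\delta$, \eqref{theta} holds for them for either value of $\kappa$.

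\smallskip\noindent
\emph{Step 1. A cocycle on $W$.} For an edge $uv$ let $\gamma_{uv}$ be the closed curve formed by $[u,v]$, the rungs of $u$ and $v$, and the arc of $I\setminus\{o\}$ between $\pi(u)$ and $\pi(v)$. Its length is at most $\lambda+2h+\delta$. Put $z(uv)=\nu(\gamma_{uv})$.

Consider a triangle, and name its vertices $u,v,w$ so that $\pi(v)$ lies between $\pi(u)$ and $\pi(w)$ in the interval $I\setminus\{o\}$. These three points may coincide. Let $c$ be the rung of $v$. Let $a$ follow $[v,u]$, the rung of $u$, and the arc of $I\setminus\{o\}$ from $\pi(u)$ to $\pi(v)$. Define $b$ in the same way with $w$ in place of $u$. The two arcs of $I$ do not overlap, so the triple is admissible. Move (c) turns $ab^{-1}$ into $\gamma_{uw}$, and \eqref{theta} gives $z(uw)=z(uv)+z(vw)$. Adding these identities over all triangles, we get
\begin{equation}\label{boundarysum}
\sum_{e\subset\partial W}z(e)=0.
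\end{equation}

\smallskip\noindent
\emph{Step 2. The sum of $z$ over the edges of $I$ is $\nu(I)$.} The rungs of the vertices on $I$ are constant. If an edge $e\subset I$ does not contain $o$, then moves (c) and (b) contract $\gamma_e$ to a point. If it contains $o$, then $\gamma_e$ is obtained from $I$ by move (c).

\smallskip\noindent
\emph{Step 3. The sum of $z$ over the edges of $O$ is $\nu(O)$.} Let $v_0,\dots,v_m=v_0$ be the vertices of $O$ in cyclic order, and let $x_j=\pi(v_j)$. Minimizing geodesics from $P$ to different points of $f^{-1}(t)$ meet only at $P$. So the rungs of the $v_j$ are disjoint arcs crossing the annulus bounded by $I$ and $O$. (If $M$ is a plane, take this annulus in its one-point compactification.) Hence the points $x_j$ lie on $I$ in the same cyclic order. They divide $I$ into arcs $I_j$ from $x_j$ to $x_{j+1}$.

Let $Q_j$ be the closed curve formed by $[v_j,v_{j+1}]$, $I_j$ and the rungs of $v_j$ and $v_{j+1}$. If $o\notin I_j$, then $Q_j=\gamma_{v_jv_{j+1}}$. For the one value of $j$ with $o\in I_j$, let $a$ and $b$ be the two arcs of $I$ from $x_j$ to $x_{j+1}$, and let $c$ consist of the two rungs and $[v_j,v_{j+1}]$. This triple is admissible, so $z(v_jv_{j+1})=\nu(Q_j)+\nu(I)$ for this $j$. Thus
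\begin{equation}\label{outersum}
\sum_{e\subset O}z(e)=\nu(I)+\sum_{j=0}^{m-1}\nu(Q_j).
\end{equation}

We now pass from $I$ to $O$ by adding the curves $Q_j$ one at a time. To keep the lengths under control we first choose the starting vertex. Let $p_j=d(v_j,v_{j+1})$, $q_j=|I_j|$ and $\Delta=\sum_j(p_j-q_j)$. The numbers $p_j-q_j-\Delta/m$ add up to zero. Renumber the vertices cyclically, starting where the partial sums of these numbers are largest. Then all their partial sums are non-positive, and therefore
\begin{equation}\label{start}
\sum_{i<j}p_i+\sum_{i\geq j}q_i\ \leq\ \sum_iq_i+\frac jm\Delta\ \leq\ \max\Big\{\sum_ip_i,\sum_iq_i\Big\}\ \leq\ \lambda
\end{equation}
for $0\leq j\leq m$.

Let $H_j$ be the closed curve that goes from $x_0$ to $v_0$ along the rung, follows the geodesic polygon $v_0v_1\dots v_j$, goes to $x_j$ along the rung, and returns to $x_0$ along $I_j,\dots,I_{m-1}$. By \eqref{start}, $|H_j|\leq\lambda+2h$. Move (b) turns $H_0$ into $I$. Moves (a) and (b) turn $H_m$ into the polygon $v_0\dots v_m$, which is obtained from $O$ by moves (c). So $\nu(H_0)=\nu(I)$ and $\nu(H_m)=\nu(O)$.

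For $j<m$ consider three paths from $v_j$ to $x_{j+1}$. The path $a$ is the rung of $v_j$ followed by $I_j$, the path $b$ is the rest of $H_j$, and $c$ is $[v_j,v_{j+1}]$ followed by the rung of $v_{j+1}$. The three closed curves are $H_j$, $Q_j$ and $H_{j+1}$, and
$$|a|+|b|+2|c|\leq |H_j|+2(h+\delta)\leq\lambda+4h+2\delta.$$
So the triple is admissible, and $\nu(H_{j+1})=\nu(H_j)+\nu(Q_j)$. Summing over $j$ shows that the right side of \eqref{outersum} equals $\nu(O)$.

\smallskip
Steps 2 and 3 turn \eqref{boundarysum} into \eqref{oneband}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{impossible}]
Fix $\lambda\in(0,L)$. For $i=0,1$ let $X_i$ be the set of regular $t$ with $\ell(t)\leq\lambda$ and $N(t)=i$. By Definition \ref{index}(2), $X_1$ contains all sufficiently small $t>0$. By the same property and \eqref{coarea}, $X_0$ contains arbitrarily large numbers. By Lemma \ref{band}, the distance between $X_0$ and $X_1$ is at least $(L-\lambda)/\kappa$.

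Take $y\in X_0$, let $\alpha=\sup (X_1\cap(0,y])$, and let $\beta=\inf(X_0\cap[\alpha,y])$. Then $\beta-\alpha\geq(L-\lambda)/\kappa$. The interval $(\alpha,\beta)$ meets neither set, so $\ell>\lambda$ almost everywhere on it. Consequently
$$A=\int_0^\infty\operatorname{meas}\{t:\ell(t)>\lambda\}\,d\lambda\ \geq\ \int_0^L\frac{L-\lambda}{\kappa}\,d\lambda=\frac{L^2}{2\kappa}.$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{displacement}]
Any two points of a closed curve $\gamma$ of length less than $2D$ are at distance less than $D$. So the connected set $T(\gamma)$ is disjoint from $\gamma$. Fix $P$. For $\gamma\in\Omega_{2D}$ avoiding $P$, let $\nu(\gamma)$ be the intersection number modulo $2$ of $\gamma$ with a path from $P$ to $T(\gamma)$. Since $M$ is a sphere, this does not depend on the path. Properties (1) and (2) of Definition \ref{index} are immediate.

Suppose that the three closed curves in \eqref{theta} are shorter than $2D$. Any two points of $\Theta=a\cup b\cup c$ lie on one of these curves, so $T(\Theta)$ is disjoint from $\Theta$. One path from $P$ to $T(\Theta)$ then computes all three values, and \eqref{theta} is the additivity of intersection numbers. Thus $\nu$ is a strong $2D$-index, and $A\geq D^2$.
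\end{proof}

\section{Weak fillings of curves and flowers.}

If $M$ is a sphere, put $E=\emptyset$. If $M$ is a plane, we use an observation of V. Bangert (\cite{Ba}; see also \cite{C} and \cite[Section 1]{CLNR}): since the area is finite, the end of $M$ is cut off by a simple geodesic loop whose angle on the unbounded side is at most $\pi$. Let $E$ be the closure of the unbounded side. It is locally convex. In both cases the \emph{core} $C=M\setminus E$ is non-empty, open, connected and relatively compact.

Fix $L>0$ and let $K$ be the closed $(L+2)$-neighbourhood of $C$. Until the last subsection we assume:
\begin{equation}\label{assumption}
\text{$K$ contains no non-constant closed geodesic of length less than $L$.}
\end{equation}
Our aim is to construct an $L$-index.

\subsection{Filling closed curves.}
Choose $r\in(0,1/10)$ such that $10r$ is less than the injectivity and convexity radii at all points of $K$, and such that a minimizing geodesic of length less than $r$ with endpoints in $E\cap K$ lies in $E$. Choose an even integer $k$ with $4L/k<r$.

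For $\gamma\in\Omega_L$ meeting the open $1$-neighbourhood of $C$, define the Birkhoff shortening $B\gamma$ as follows. First replace $\gamma$ on each interval $[2i/k,(2i+2)/k]$ by the minimizing geodesic of constant speed with the same endpoints. Then do the same on the intervals $[(2i-1)/k,(2i+1)/k]$. The map $B$ is continuous and commutes with the reversal $s\mapsto -s$. It does not increase the Lipschitz constant, the length or the energy.

We have $d(\gamma(s),B\gamma(s))<r$ for all $s$. The minimizing geodesics between these points form a cylinder, which we call the \emph{track} of $\gamma$. If $\gamma\subset E$, then $B\gamma$ and the track lie in $E$. For a curve $\gamma\subset K$ shorter than $r$, the minimizing geodesics from $\gamma(0)$ to the points of $\gamma$ form a disc, the \emph{cone} of $\gamma$. It also lies in $E$ if $\gamma$ does.

\begin{lemma}\label{stop}
For every $\gamma\in\Omega_L$ there is $j\geq0$ such that $B^j\gamma$ is defined and either $B^j\gamma$ is disjoint from $\bar C$, or $j\geq1$ and $|B^j\gamma|<r$.
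\end{lemma}

\begin{proof}
Otherwise all the curves $B^j\gamma$, $j\geq 1$, are defined, meet $\bar C$, and have length at least $r$. They are geodesic polygons in $K$ with $k/2$ sides, so a subsequence converges to such a polygon $\gamma_\infty$ with $r\leq|\gamma_\infty|<L$. The energy is continuous on these polygons and monotone along the sequence. Hence $\gamma_\infty$ and $B\gamma_\infty$ have the same energy. This forces $\gamma_\infty$ to be a closed geodesic, contrary to \eqref{assumption}.
\end{proof}

Call a curve \emph{terminal} if it lies in $E$ or is shorter than $r$. Given $\gamma\in\Omega_L$, choose $j$ such that $B^j\gamma$ is defined and terminal. The \emph{weak filling} $\Phi(\gamma)$ is the sum of the tracks of $\gamma,B\gamma,\dots,B^{j-1}\gamma$, to which we add the cone of $B^j\gamma$ if $B^j\gamma\not\subset E$. It is a singular $2$-chain whose boundary is $\gamma$ modulo chains in $E$. For $x\in C$ not on $\gamma$, let
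$$w_\gamma(x)\in H_2(M,M\setminus\{x\})=\Z_2$$
be the class of $\Phi(\gamma)$.

\begin{lemma}\label{winding}
The number $w_\gamma(x)$ does not depend on $j$. For fixed $x\in C$, the function $\gamma\mapsto w_\gamma(x)$ has properties {\rm(1)} and {\rm(2)} of Definition \ref{index} with $P=x$.
\end{lemma}

\begin{proof}
The map $B$ takes terminal curves to terminal curves, so it suffices to compare $j$ with $j+1$. If $B^j\gamma\subset E$, the two fillings differ by a track contained in $E$. Otherwise, modulo $E$, they differ by the sum of the track of $B^j\gamma$ and the cones of $B^j\gamma$ and $B^{j+1}\gamma$. This is a cycle in a ball of radius $3r$, and so it is a boundary.

To prove local constancy, take the least $j$ given by Lemma \ref{stop}. The earlier iterates meet $\bar C$, so $B^j$ is defined and continuous near $\gamma$. Both alternatives of that lemma are open conditions; for the second one this is because the length of $B^j\gamma$ is continuous when $j\geq 1$. We can therefore use the same $j$ for all $\gamma'$ near $\gamma$. In the first case no cones occur. In the second case we may add the cone for every $\gamma'$, since a cone contained in $E$ does not affect the class. The cylinders and discs forming $\Phi(\gamma')$ are then uniformly close to those forming $\Phi(\gamma)$. So the two chains are homotopic through chains whose boundaries avoid $x$, and $w_{\gamma'}(x)=w_\gamma(x)$.

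The whole construction commutes with reversal. The remaining assertions follow by taking $j=0$. A constant curve or a curve in $E$ gives $0$, and the cone of a small metric circle around $x$ covers $x$ once.
\end{proof}

\subsection{From curves to flowers.}
A \emph{flower} will mean a pair $(\gamma_1,\gamma_2)$ of loops with a common base point and with total length $|\gamma_1|+|\gamma_2|<L$. It can be filled petal by petal, or as the single curve $\gamma_1\gamma_2$. The two results agree.

\begin{lemma}\label{flowers}
For every flower and every $x\in C$ not on it,
$$w_{\gamma_1\gamma_2}(x)=w_{\gamma_1}(x)+w_{\gamma_2}(x).$$
\end{lemma}

\begin{proof}
The $1$-cycle $\gamma_1\gamma_2+\gamma_1+\gamma_2$ bounds a $2$-chain in the image of the flower. Adding this chain to $\Phi(\gamma_1\gamma_2)+\Phi(\gamma_1)+\Phi(\gamma_2)$ gives a cycle modulo $E$. Since $C$ is connected, this cycle has the same degree at all points of $C$. So the sum
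$$w_{\gamma_1\gamma_2}(x)+w_{\gamma_1}(x)+w_{\gamma_2}(x)$$
does not depend on $x$. Call it the \emph{defect} of the flower.

Describe a flower by a curve $\gamma\in\Omega_L$ and a number $\tau\in[0,1]$ with $\gamma(\tau)=\gamma(0)$. The petals $s\mapsto\gamma(\tau s)$ and $s\mapsto\gamma(\tau+(1-\tau)s)$ belong to $\Omega_L$ and depend continuously on $(\gamma,\tau)$. The image of a flower has zero area, so it misses some $x\in C$. By Lemma \ref{winding}, the defect is a locally constant function of $(\gamma,\tau)$. It does not depend on the parametrization. It vanishes if one petal is constant, and also if the flower lies in $E$.

Suppose that there are flowers with defect $1$. They all meet $C$, and so lie in $K$. Take a sequence of them whose total lengths tend to the infimum, and parametrize them with constant speed. By the Arzel\`a--Ascoli theorem, a subsequence converges to a shortest flower with defect $1$. Both of its petals are non-constant.

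All nearby flowers also have defect $1$, so none of them is shorter. Replacing short arcs by minimizing geodesics shows that both petals are geodesic loops. Moving the flower by the flow of a vector field, and using the first variation formula, shows that the four outgoing unit tangent vectors at the base point satisfy
$$u_1+u_2+u_3+u_4=0.$$
Four unit vectors in a plane with zero sum form two pairs of opposite vectors. This is clear if $u_1+u_2=0$. Otherwise $u_1+u_2$ has only one representation as a sum of two unit vectors, so $\{-u_3,-u_4\}=\{u_1,u_2\}$.

Join the four ends of the petals according to these pairs. We get one or two closed geodesics in $K$ of total length less than $L$, contrary to \eqref{assumption}.
\end{proof}

\subsection{Proof of Theorem \ref{surfaces}.}
Assume \eqref{assumption}, fix $P\in C$, and put $\nu(\gamma)=w_\gamma(P)$. If $a,b,c$ are as in Definition \ref{index}(3), then $(ac^{-1},cb^{-1})$ is a flower of total length $|a|+|b|+2|c|<L$. Move (b) turns the product of its petals into $ab^{-1}$, so Lemma \ref{flowers} gives \eqref{theta}. Together with Lemma \ref{winding}, this shows that $\nu$ is an $L$-index. By Proposition \ref{impossible}, $L\leq\sqrt{8A}$.

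Hence \eqref{assumption} fails for $L=\sqrt{8A}+1/i$ for every integer $i\geq1$. The resulting closed geodesics lie in one compact set, and their lengths are bounded below by the injectivity radius on that set. A subsequence converges to a non-constant closed geodesic of length at most $\sqrt{8A}=2\sqrt{2A}$. \qed

\section{Small volume without short geodesic nets.}

It remains to prove Theorem \ref{example}. In our manifolds one family of circles shrinks towards each of the two ends. A net can be in equilibrium only if the forces of the two families cancel, and we will see that this makes it long.

Use coordinates $t\in\R$, $x,y\in\R/\Z$ and $z\in(\R/\Z)^{n-3}$. Let $\sigma(t)=1/(1+e^{-t})$, so that $\sigma'=\sigma(1-\sigma)$. For $\varepsilon>0$ consider the metric
$$g=dt^2+\varepsilon^2\sigma(t)\,dx^2+9\,(1-\sigma(t))\,dy^2+|dz|^2.$$
It is complete, because $t$ is a proper $1$-Lipschitz function. Its volume is
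$$3\varepsilon\int_\R\sqrt{\sigma(1-\sigma)}\,dt=3\varepsilon\int_\R\frac{dt}{2\cosh(t/2)}=3\pi\varepsilon,$$
which equals $v$ for $\varepsilon=v/(3\pi)$.

Suppose that $\Gamma$ is a geodesic net of length $\ell<1$. Parametrize its edges by arclength, and write $\int_\Gamma$ for the sum of the integrals over all edges. If $V$ is a continuous vector field along the net, smooth on each edge, then the balancing condition gives
\begin{equation}\label{balance}
\int_\Gamma\frac{d}{ds}\langle V,\dot\gamma\rangle=0.
\end{equation}
Put $X=\int_\Gamma\varepsilon^2\dot x^2$ and $Y=\int_\Gamma 9\dot y^2$.

The logarithms of $\sigma$, $1-\sigma$ and $\sigma'$ are $1$-Lipschitz functions of $t$. Since $\Gamma$ is connected and $\ell<1$, each of these three functions varies on $\Gamma$ by a factor of at most $e$. Along a geodesic, $\ddot t=\frac12\sigma'(t)(\varepsilon^2\dot x^2-9\dot y^2)$. So \eqref{balance} for $V=\partial_t$ reads $\int_\Gamma\sigma'\varepsilon^2\dot x^2=\int_\Gamma9\sigma'\dot y^2$, and therefore
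\begin{equation}\label{compare}
e^{-1}Y\leq X\leq eY.
\end{equation}
Let $\sigma_0$ be the value of $\sigma$ at some point of $\Gamma$. The edges have unit speed, so
$$\ell\ \geq\ \int_\Gamma\big(\sigma\varepsilon^2\dot x^2+9(1-\sigma)\dot y^2\big)\ \geq\ e^{-1}\big(\sigma_0X+(1-\sigma_0)Y\big)\ \geq\ e^{-2}Y.$$
By the Cauchy--Schwarz inequality,
$$\int_\Gamma|\dot y|\ \leq\ \tfrac13\sqrt{\ell\,Y}\ \leq\ \tfrac e3\,\ell\ <\ 1.$$

Thus no simple cycle of the graph winds around the $y$-circle, and $y$ lifts to a real-valued function $\tilde y$ on the graph. The field $\partial_y$ is a Killing field, so $\langle\partial_y,\dot\gamma\rangle=9(1-\sigma)\dot y$ is constant on each edge. For $V=\tilde y\,\partial_y$, formula \eqref{balance} becomes $\int_\Gamma9(1-\sigma)\dot y^2=0$. Hence $Y=0$, and $X=0$ by \eqref{compare}.

Since $\ell<1$, each coordinate of $z$ also lifts to a real-valued function, and the same argument gives $\dot z=0$. So all edges are tangent to $\partial_t$. At a vertex where $t$ is largest, every outgoing unit vector then equals $-\partial_t$, and the balancing condition fails. This contradiction proves Theorem \ref{example}. \qed

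\end{document}
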